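# KOSZULNESS OF MONOMIAL CURVES IS UNDECIDABLE

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

0. Introduction.
1. Koszul algebras and sumsets.
2. Monomial curves.
3. Automata and Koszul complexes.
4. Undecidability.

## 0. Introduction.

**(0.1)** This paper settles the decision problem for the Koszul property of toric rings. No algorithm exists, even for toric rings of Krull dimension two, and this is so over every field.

Let $E$ be a finite set of integers with least element $0$ and greatest element $N>0$. For a field $k$ put
$$k[E]=k[\,\xi^{N-a}\tau^{a} : a\in E\,]\subset k[\xi,\tau],$$
the listed generators having degree 1. This is the homogeneous coordinate ring of a projective monomial curve. To every Turing machine we attach, effectively, a set $E$ with the following property (Theorem 4.2.1):

> *For every field $k$ the ring $k[E]$ is defined by quadrics, and it is Koszul if and only if the machine does not halt on the blank tape.*

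We prove the same for Cohen–Macaulay tangent cones of numerical semigroup rings.

**(0.2)** We recall some background. A graded algebra is Koszul [Pr] if the minimal free resolution of its residue field is linear. The resolution is usually infinite. Thus a finite computation can refute Koszulness, whereas to establish it one needs some structure, such as a quadratic Gröbner basis or a Koszul filtration; see [CDR] [PP].

For toric rings the question is combinatorial. By Peeva, Reiner and Sturmfels [PRS], Koszulness means that all intervals of the underlying semigroup are Cohen–Macaulay posets. Roos and Sturmfels [RS] and Ohsugi and Hibi [OH] found quadratic toric rings which are not Koszul, and Koszul ones without a quadratic Gröbner basis. Individual cases can be difficult, as the pinched Veronese ring shows [Cav]. The Koszul property for numerical semigroups was studied by Herzog and Stamate [HS]. To our knowledge, the existence of a general decision procedure has remained open in both settings.

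**(0.3)** Chapter 1 collects the facts about Poincaré series which we use. It also introduces the algebras $A(X,H)$, whose multiplication table is a part of the addition table of a finite set $X$.

In Chapter 2 we place an arbitrary $A(X,H)$ inside a hyperplane section of a monomial curve. The curve is chosen so that the first nonlinear syzygy occurs at the same step for both rings.

**(0.4)** Chapter 3 uses Koszul duality. The dual of a tensor product of two square-zero algebras is a tensor product of two free associative algebras. Hence a Koszul complex over such an algebra has a basis indexed by pairs of words, and we read these as the two halves of a tape. The difficulty is to make the differential perform a computation while the multiplication remains an addition table. We achieve this by taking the letters to be arrows of a quiver, and the rules to be changes of the middle vertex in a path of length two.

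Chapter 4 passes from Turing machines to the automata of Chapter 3 and draws the consequences.

**(0.5)** The closest earlier result is due to Anick [An]. He encoded Diophantine equations in the Hilbert series of quadratic algebras. Undecidability of Koszulness for *general* quadratic algebras in characteristic 0 can be extracted from his work, and we claim no novelty for that. The commutative rings which arise there are Artinian, not toric. Roos [Ro] found non-Koszul commutative algebras in a fixed number of variables whose resolutions are linear for arbitrarily many steps.

The use of modules over a product of two free algebras to produce commutative rings with complicated homology goes back to Löfwall and Roos [LR] and Jacobsson [Ja]. Roos and Sturmfels [RS] transferred one such pathology, an irrational Poincaré series, to a particular monomial curve. The reduction in §4.1 is of a familiar kind, cf. [Car]; we include it for completeness.

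**(0.6)** Our projective curves are singular and are not arithmetically Cohen–Macaulay. We obtain nothing about the decision problem restricted to normal toric rings.

## 1. KOSZUL ALGEBRAS AND SUMSETS.

### 1.1. Preliminaries on Poincaré series.

**(1.1.1)** Fix a field $k$. An *algebra* means a finitely generated commutative graded $k$-algebra $D=k\oplus D_+$, where $D_+$ lies in positive degrees. For a finitely generated graded $D$-module $M$ put
$$P^D_M(s,t)=\sum_{i,j}\dim \operatorname{Tor}^D_i(M,k)_j\;s^it^j,\qquad P_D=P^D_k .$$
We call $D$ *$n$-linear* if $\operatorname{Tor}_i^D(k,k)_j=0$ whenever $i\le n$ and $j\neq i$. Equivalently, $P_D$ is a series in $st$ modulo $s^{n+1}$. Thus $D$ is quadratic if and only if it is 2-linear, and Koszul if and only if it is $n$-linear for all $n$.

The fibre product $D'\times_kD''$ is $k\oplus D'_+\oplus D''_+$ with $D'_+D''_+=0$. The trivial extension $B\ltimes M$ of an algebra $B$ by a positively graded module $M$ is $B\oplus M$ with $M^2=0$.

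**(1.1.2)** We use the following known facts.

(a) If $z\in D_1$ is a nonzerodivisor, then $P_D=(1+st)P_{D/zD}$. See [BF] [CDR].

(b) $P_{D'\times_kD''}^{-1}=P_{D'}^{-1}+P_{D''}^{-1}-1$. See [DK].

(c) $P_{B\ltimes M}=P_B\,(1-sP^B_M)^{-1}$. See [Gu].

(d) An algebra generated in degree 1 whose ideal of relations has a Gröbner basis of quadrics is Koszul. See [Fr] [CDR].

Two more facts follow directly from the bar complex. If $D'$ is a graded retract of $D$, then $P_{D'}\le P_D$ coefficientwise. If $D$ has an exhaustive multiplicative filtration $D^{(0)}\subset D^{(1)}\subset\cdots$ by graded subspaces with $1\in D^{(0)}$, then $P_D\le P_{\operatorname{gr}D}$ coefficientwise. The series of $\operatorname{gr}D$ is taken with respect to the original grading.

In particular, by (b) and the fact about retracts, a fibre product is $n$-linear if and only if both factors are.

**(1.1.3) Lemma.** *Let $D=A'\oplus C_+$, where $A'$ is a graded subalgebra and $C_+$ is a graded ideal. Suppose that $C=k\oplus C_+$ is a Koszul algebra. Then $D$ is $n$-linear if and only if $A'$ is $n$-linear.*

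*Proof:* The algebra $A'$ is a retract of $D$, which gives one implication. For the other, put
$$D^{(p)}=C\oplus A'_1\oplus\dots\oplus A'_p .$$
Since $C_+$ is an ideal, this filtration is multiplicative. Also $A'_+C_+\subset D^{(0)}$, so these products vanish in $\operatorname{gr}D$. Hence $\operatorname{gr}D=A'\times_kC$. If $A'$ is $n$-linear, then so is $\operatorname{gr}D$, and therefore so is $D$. ∎

### 1.2. The algebra of an additive pair.

**(1.2.1) Definition.** *An additive pair $(X,H)$ consists of a nonempty finite set $X\subset\mathbf Z^d$ and a subset $H\subset X+X$. Its algebra $A(X,H)$ has basis $1$ in degree $0$, basis $e_x$ $(x\in X)$ in degree $1$, basis $e_h$ $(h\in H)$ in degree $2$, and is zero in higher degrees. The multiplication is*
$$e_xe_{x'}=\begin{cases}e_{x+x'}&\text{if }x+x'\in H,\\ 0&\text{otherwise.}\end{cases}$$

**(1.2.2) Examples.** The pair $X=\{0,1\}$, $H=\{1\}$ gives the Koszul algebra $k[x,y]/(x^2,y^2)$. The pair $X=\{1\}$, $H=\{2\}$ gives $k[x]/(x^3)$, which is not quadratic.

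**(1.2.3) Normalization.** The algebra does not change if we apply a homomorphism $\mathbf Z^d\to\mathbf Z$ which is injective on $X+X$, and hence on $X$. One such homomorphism is $(v_i)\mapsto\sum v_ib^i$, where $b$ exceeds twice the absolute value of every coordinate occurring in $X+X$. Nor does the algebra change if we translate $X$ by $c$ and $H$ by $2c$.

We can therefore replace any additive pair, effectively and independently of $k$, by one in which $X$ is a set of integers and
$$X\subset[\mu,\tfrac32\mu),\qquad\text{hence}\qquad X+X\subset[2\mu,3\mu),$$
for some integer $\mu\ge1$. Such a pair will be called *normalized*. From now on intervals consist of integers.

## 2. MONOMIAL CURVES.

### 2.1. The projective curve of an additive pair.

**(2.1.1)** Let $(X,H)$ be normalized. Put
$$K=3\mu,\qquad N=2K,\qquad W=(X+X)\setminus H,$$
$$E=E(X,H)=\{0\}\cup X\cup W\cup[K,N].$$
Let $k\oplus kW$ be the square-zero algebra with $W$ as a basis in degree 1, and put
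$$A'=A(X,H)\times_k(k\oplus kW).$$
The second factor is Koszul. So $A'$ is $n$-linear if and only if $A(X,H)$ is.

**(2.1.2) Theorem.** *For every $n$, the ring $k[E]$ is $n$-linear if and only if $A(X,H)$ is $n$-linear.*

**(2.1.3) Example.** Take $\mu=1$ and $X=\{1\}$. For $H=\emptyset$ we get $E=[0,6]$, the rational normal sextic. For $H=\{2\}$ we get $E=\{0,1,3,4,5,6\}$, and the relation $1+1+1=0+0+3$ is a minimal cubic equation of the curve.

**(2.1.4) The hyperplane section.** Let $\Gamma$ be the additive monoid generated by $E$. For $c\in\Gamma$ let $\ell(c)$ be the least number of elements of $E$ with sum $c$. The degree $j$ part of $k[E]$ has the basis $\xi^{jN-c}\tau^c$ with $\ell(c)\le j$. Consequently
$$D=k[E]/(\xi^N)$$
has a basis $e_c$, $c\in\Gamma$, with $\deg e_c=\ell(c)$. The product $e_ce_{c'}$ equals $e_{c+c'}$ if $\ell(c+c')=\ell(c)+\ell(c')$, and is zero otherwise.

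Every nonzero element of $E$ is at least $\mu$, and those outside $X$ are at least $2\mu$. For $j\ge2$, the sums of $j$ elements of $[K,N]$ fill the interval $[jK,jN]$, which contains $[(j-1)N,jN]$. It follows that
$$\Gamma=\{0\}\cup X\cup W\cup H\cup[K,\infty),$$
and that
$$\ell=1\ \text{ on } X\cup W,\qquad \ell=2\ \text{ on }H,\qquad \ell(c)=\lceil c/N\rceil\ \text{ for } c\ge K .$$

**(2.1.5) Proof of Theorem 2.1.2.** By (1.1.2)(a) we may replace $k[E]$ by $D$.

Let $c,c'\in X\cup W\cup H$. If both lie in $X$, then $e_ce_{c'}$ is given by the rule of (1.2.1). Otherwise $c+c'\in[K,N]$, so $\ell(c+c')=1$ and $e_ce_{c'}=0$. Thus the $e_c$ with $c<K$ span a subalgebra isomorphic to $A'$. The $e_c$ with $c\ge K$ span a complementary ideal $C_+$. By Lemma 1.1.3 it remains to show that $C=k\oplus C_+$ is Koszul.

The algebra $C$ is generated by $y_i=e_{N-i}$, $0\le i\le K$, and $\dim C_j=N$ for $j\ge2$. These generators satisfy $y_K^2=0$ and, for $0<i,i'<K$,
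$$y_iy_{i'}=\begin{cases}y_0\,y_{i+i'}&\text{if }i+i'\le K,\\ y_K\,y_{i+i'-K}&\text{if }i+i'>K.\end{cases}$$
Take a term order which refines the weight $i(K-i)$ of $y_i$. The weight of the left side exceeds that of the right side by $2ii'$ in the first case and by $2(K-i)(K-i')$ in the second. So the left sides are the leading terms.

A monomial divisible by none of the leading terms has the form
$$y_0^a\cdot u\cdot v,\qquad u\in\{1,y_1,\dots,y_{K-1}\},\quad v\in\{1,y_K\}.$$
There are $2K=N$ such monomials in each degree $j\ge2$. Hence our quadrics form a Gröbner basis, and $C$ is Koszul by (1.1.2)(d). ∎

### 2.2. Tangent cones of numerical semigroups.

**(2.2.1)** Keep the notation of §2.1. Let $S$ be the numerical semigroup generated by the numbers $N+a$, where $a\in E$ and $a<N$. Let $G_k(E)$ be the associated graded ring of $k[[S]]$ with respect to its maximal ideal.

For $\sigma\in S$ let $\operatorname{ord}\sigma$ be the greatest number of generators with sum $\sigma$. The ring $G_k(E)$ has a basis $g_\sigma$, $\sigma\in S$, with $\deg g_\sigma=\operatorname{ord}\sigma$. The product $g_\sigma g_{\sigma'}$ equals $g_{\sigma+\sigma'}$ if the orders add, and is zero otherwise.

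**(2.2.2) Theorem.** *The ring $G_k(E)$ is Cohen–Macaulay. For every $n$, it is $n$-linear if and only if $A(X,H)$ is $n$-linear.*

*Proof:* Let $Z=[0,K)\setminus\Gamma$ be the set of gaps of $\Gamma$. Write a nonnegative integer as $jN+c$ with $0\le c<N$. It cannot be a sum of more than $j$ generators, and it is a sum of exactly $j$ if and only if $c\in\Gamma$ and $\ell(c)\le j$. All generators lie in $[N,2N)$. For $c\in Z$ we have $3N+c=(N+K)+(N+K+c)$. These remarks give the following description of $S$.

- If $c\in\Gamma$, then $jN+c\in S$ exactly when $j\ge\ell(c)$, and its order is $j$.
- If $c\in Z$, then $jN+c\in S$ exactly when $j\ge3$, and its order is $j-1$.

Thus $\operatorname{ord}(\sigma+N)=\operatorname{ord}\sigma+1$ for all $\sigma\in S$. So $g_N$ is a nonzerodivisor, and the one-dimensional ring $G_k(E)$ is Cohen–Macaulay.

The quotient $D=G_k(E)/(g_N)$ is the direct sum of two subspaces. The first has the basis
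$$1,\qquad g_{N+a}\ \ (a\in X\cup W),\qquad g_{2N+h}\ \ (h\in H).$$
It is a subalgebra isomorphic to $A'$. Indeed, for $a,a'\in X\cup W$ we have $a+a'<N$, and $g_{2N+a+a'}$ is nonzero in $D$ exactly when $a+a'\in H$. The second subspace, $C_+$, has the basis
$$y_i=g_{N+K+i}\ \ (0\le i<K)\ \text{ in degree }1,\qquad g_{3N+c}\ \ (c\in Z)\ \text{ in degree }2 .$$
It is an ideal, because $D_3=0$ and a product of two generators involving some $y_i$ has index at least $2N+K$.

In $C=k\oplus C_+$ the product $y_iy_{i'}$ equals $y_0y_{i+i'}\neq0$ if $i+i'\in Z$, and is zero otherwise. Use the reverse lexicographic order with $y_0$ smallest. The only quadratic monomials outside the initial ideal are $y_0y_c$, $c\in Z$. Since $0\notin Z$, every cubic monomial has a quadratic divisor in the initial ideal. So $C$ is Koszul by (1.1.2)(d), and we conclude by Lemma 1.1.3 and (1.1.2)(a). ∎

## 3. AUTOMATA AND KOSZUL COMPLEXES.

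### 3.1. Automata between two walls.

**(3.1.1) Definition.** *An automaton $F$ consists of the following data:*

(i) *four disjoint finite sets $\Sigma_p$, $p\in\mathbf Z/4$, each with a marked element, called the wall and denoted $\#$;*

(ii) *partial maps $F:\Sigma_p\times\Sigma_p\to\Sigma_{p+1}$ such that $F(a,a)$ is never defined.*

We call $p$ the *phase*. The symbol $\#$ always denotes the wall of the phase required by the context.

**(3.1.2)** A *row* of width $m\ge1$ and phase $p$ is a sequence of elements of $\Sigma_p$ of the form
$$(\#,y_1,\dots,y_m)\quad(p\text{ even}),\qquad\qquad(z_1,\dots,z_m,\#)\quad(p\text{ odd}).$$
Suppose that $F$ is defined on all $m$ consecutive pairs of a row. The $m$ values, with a wall added on the appropriate side, form a row of phase $p+1$, called the *successor*. A row is *immortal* if successors can be taken indefinitely.

Let $m(F)$ be the least width of an immortal row, with $m(F)=\infty$ if there is none.

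### 3.2. The quiver of an automaton.

**(3.2.1)** We define a quiver with vertex set $V=V_L\sqcup V_R$. The set $V_L$ consists of a symbol $\vdash$ and all pairs of even phase in the domain of $F$. The set $V_R$ consists of a symbol $\dashv$ and all pairs of odd phase in the domain of $F$. There are three sets of arrows.

- The set $L$ consists of the arrows $(a,b)\to(b,c)$ and $\vdash\,\to(\#,b)$ between vertices of $V_L$.
- The set $R$ consists of the arrows $(a,b)\to(b,c)$ and $(a,\#)\to\,\dashv$ between vertices of $V_R$.
- The set $Q$ consists of the arrows $(a,b)\to(c,d)$ from $V_L$ to $V_R$ such that $b=F(c,d)$ or $c=F(a,b)$.

An arrow of $Q$ is *right-moving* if $b=F(c,d)$, and *left-moving* if $c=F(a,b)$. The phase of its tail minus the phase of its head is $1$ in the first case and $-1$ in the second. As phases lie in $\mathbf Z/4$, the two cases exclude each other.

The quiver has no multiple arrows, no loops (by (3.1.1)(ii)), and no arrows from $V_R$ to $V_L$. We assume that it has at least one arrow, as will be the case in Chapter 4.

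**(3.2.2)** We write paths from left to right. A path of length two from $V_L$ to $V_R$ has the form $lq$ or $qr$, with $l\in L$, $q\in Q$, $r\in R$. Call it *outgoing* if it is $lq$ with $q$ right-moving, or $qr$ with $q$ left-moving.

**(3.2.3) Lemma.** *Given $\alpha\in V_L$ and $\gamma\in V_R$, there is at most one outgoing path from $\alpha$ to $\gamma$. It exists if and only if one of the following cases occurs and the pair in the last column lies in the domain of $F$.*

| | $\alpha$ | $\gamma$ | Form of the path | Middle vertex |
|---|---|---|---|---|
| (i) | $(a,b)$, phase $p+1$ | a pair of phase $p$ | $lq$ | $(b,F(\gamma))$ |
| (ii) | a pair | $\dashv$ | $qr$ | $(F(\alpha),\#)$ |
| (iii) | a pair of phase $p$ | $(c,d)$, phase $p+1$ | $qr$ | $(F(\alpha),c)$ |
| (iv) | $\vdash$ | a pair | $lq$ | $(\#,F(\gamma))$ |

*Proof:* Arrows of $L$ and $R$ between pairs preserve the phase. So if $\alpha$ and $\gamma$ are both pairs, their phases determine the direction of $q$, and hence the form of an outgoing path. The remaining cases follow from the fact that no arrow of $Q$ meets $\vdash$ or $\dashv$. Once the form is known, the two arrows determine the two entries of the middle vertex as shown. ∎

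**(3.2.4) The additive pair.** Let $H_0$ be the set of pairs $(\alpha,\gamma)$ joined by an outgoing path. Let $\varepsilon_v$, $v\in V$, be the standard basis of $\mathbf Z^V$. Give an arrow $v\to v'$ the weight $\varepsilon_{v'}-\varepsilon_v$. Distinct arrows have distinct weights, and we identify arrows with their weights. Put
$$X=L\cup Q\cup R,\qquad H=(L+R)\cup\{\varepsilon_\gamma-\varepsilon_\alpha:(\alpha,\gamma)\in H_0\},\qquad A_F=A(X,H).$$

**(3.2.5) Lemma.** *(a) For $l\in L$ and $r\in R$, the only unordered pair of arrows with sum $l+r$ is $\{l,r\}$.*

*(b) For $\alpha\in V_L$ and $\gamma\in V_R$, two arrows have sum $\varepsilon_\gamma-\varepsilon_\alpha$ if and only if, in some order, they form a path from $\alpha$ to $\gamma$.*

*Proof:* (a) The four endpoints of $l$ and $r$ are distinct. So another pair with the same sum has the same two tails and the same two heads, matched in the other way. It would contain an arrow from the tail of $r$ to the head of $l$, that is, from $V_R$ to $V_L$.

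(b) For arrows $v\to v'$ and $w\to w'$ the condition is
$$\varepsilon_{v'}+\varepsilon_{w'}+\varepsilon_\alpha=\varepsilon_v+\varepsilon_w+\varepsilon_\gamma .$$
After exchanging the arrows if necessary, $w'=\gamma$. Since $v'\neq v$, we then get $v'=w$ and $v=\alpha$. The converse is clear. ∎

**(3.2.6)** The lemma determines all products in $A_F$. We obtain
$$A_F=B\ltimes M,\qquad B=(k\oplus kL)\otimes(k\oplus kR),\qquad M=kQ\oplus kH_0 .$$
Here $k\oplus kL$ and $k\oplus kR$ are square-zero algebras, $kQ$ has degree 1, and $kH_0$ has degree 2.

Write $[lq]$ and $[qr]$ for the products of $q\in Q$ with $l\in L$ and $r\in R$. Each of them equals $(\alpha,\gamma)$ if the word in brackets is a path from $\alpha$ to $\gamma$ and $(\alpha,\gamma)\in H_0$. Otherwise it is zero.

### 3.3. The Koszul complex as a computation.

The main result of this chapter is the following.

**(3.3.1) Theorem.** *Over any field, the algebra $A_F$ is $n$-linear if and only if $n\le m(F)$.*

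The proof occupies the rest of the section.

**(3.3.2) The Koszul complex.** The quadratic dual of $k\oplus kL$ is the free associative algebra on $L$. The Koszul resolution of $k$ over $k\oplus kL$ is the free module on all words in $L$. Its differential removes an end letter and multiplies by it. The same holds for $R$.

The tensor product of these two resolutions is a linear resolution of $k$ over $B$. It has a basis $u\otimes v$, where $u$ is a word in $L$ and $v$ is a word in $R$, in homological degree $|u|+|v|$. These are arbitrary words, not necessarily paths.

Tensor this resolution with $M$. The result has a basis consisting of two kinds of words:

- *configurations* $u\,q\,v$, with $q\in Q$;
- *transitions* $u\,h\,v$, with $h\in H_0$.

In both cases we call $|u|+|v|$ the *size*. The differential vanishes on transitions. If $u=u'l$ and $v=rv'$, then
$$d(u\,q\,v)=u'[lq]\,v+(-1)^{|u|}\,u\,[qr]\,v' .$$
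The first term is omitted if $u$ is empty, and the second if $v$ is empty.

A configuration of size $i$ has internal degree $i+1$, and a transition of size $i$ has internal degree $i+2$. Hence $\operatorname{Tor}^B_i(M,k)$ fails to be concentrated in degree $i+1$ if and only if the following holds:

> $(*_i)$ There is a nonzero linear functional $\varphi$ on the span of the transitions of size $i$ such that $\varphi\circ d=0$.

Now $P_B$ is a series in $st$, and (1.1.2)(c) expresses $P_{A_F}$ as $P_B\sum_{j\ge0}(sP^B_M)^j$, with no cancellation. Therefore $A_F$ is $n$-linear if and only if $(*_i)$ fails for all $i<n$.

**(3.3.3) Past and future.** Let $c=u\,q\,v$ be a configuration. If $q$ is right-moving, put
$$c^-=u'[lq]\,v,\qquad c^+=u\,[qr]\,v'.$$
If $q$ is left-moving, exchange these two definitions. Each of $c^\pm$ is a transition or zero. The condition $\varphi\circ d=0$ says that, for all configurations $c$ of the appropriate size,
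$$\varphi(c^-)=\epsilon(c)\,\varphi(c^+),\qquad\text{where }\epsilon(c)=(-1)^{|u|+1}.\tag{3.3.4}$$

By Lemma 3.2.3, every transition $u\,h\,v$ equals $c^-$ for exactly one configuration $c$. It is obtained by replacing $h$ with its outgoing path. So whenever $c^+\neq0$, there is a unique configuration $Tc$ with
$$(Tc)^-=c^+ .$$
This defines a partial map $T$ which preserves size.

The table in (3.2.3) describes $T$. In case (i) the letter from $Q$ moves one place to the right. In case (iii) it moves one place to the left. In cases (ii) and (iv) it stays in its place and reverses direction. Each step replaces a path of length two by a path with the same endpoints.

**(3.3.5) Sweeps.** Consider a path
$$\vdash\ \to(\#,y_1)\to(z_1,z_2)\to(z_2,z_3)\to\dots\to(z_m,z_{m+1})\to\ \dashv,$$
where $z=(z_1,\dots,z_m,z_{m+1}=\#)$ is a row of odd phase and $y_1=F(z_1,z_2)$. Its arrows form a configuration $c(z)$ of size $m+1$, with right-moving $q$. We apply $T$ repeatedly.

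The first $m-1$ steps are of type (i). They create the vertices $(y_1,y_2),\dots,(y_{m-1},y_m)$, where $y_j=F(z_j,z_{j+1})$. Thus they write the successor $y$ of $z$.

Next come one step of type (ii) and $m-1$ steps of type (iii). They create the vertices $(z'_m,\#),(z'_{m-1},z'_m),\dots,(z'_1,z'_2)$, where $z'$ is the successor of $y$. A step of type (iv) then gives
$$T^{2m}c(z)=c(z').$$
Each step is defined exactly when the pair which it creates lies in the domain of $F$. It follows that *all iterates of $T$ are defined on $c(z)$ if and only if $z$ is immortal.*

The same is true of any configuration containing $c(z)$ as a subword, since the steps never involve letters outside this subword.

**(3.3.6) Lemma.** *If $(*_i)$ holds, then $m(F)\le i$.*

*Proof:* Choose a configuration $c$ of size $i+1$ with $\varphi(c^-)\ne0$. By (3.3.4), $\varphi(c^+)\neq0$. Hence $Tc$ is defined and $\varphi((Tc)^-)\neq0$. By induction all iterates of $T$ are defined on $c$.

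The letter from $Q$ cannot move in one direction forever. So at some time there is a step of type (ii), followed by zero or more steps of type (iii), and then by a step of type (iv).

The step of type (ii) produces a path which starts with the letter from $Q$ and ends at $\dashv$. Each step of type (iii) lengthens this path by one arrow. After the step of type (iv) the configuration therefore contains a subword $c(z)$, for a row $z$ of some width $m$. Comparing sizes gives $m\le i$. By (3.3.5), $z$ is immortal. ∎

**(3.3.7) Lemma.** *If there is an immortal row of width $m$, then $(*_m)$ holds.*

*Proof:* There are finitely many rows of width $m$, so there is a periodic row $z$ of odd phase. Then $c(z)$ lies on a cycle $\mathcal O$ of $T$.

The position and direction of the letter from $Q$ repeat with least period $2m$. During $2m$ steps the phase advances by $2$ in $\mathbf Z/4$. Hence $\mathcal O$ consists of an even number of blocks of $2m$ steps. All blocks have the same sequence of signs $\epsilon(c)$, so
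$$\prod_{c\in\mathcal O}\epsilon(c)=1 .$$
We can therefore choose $\psi:\mathcal O\to\{\pm1\}$ with $\psi(c)=\epsilon(c)\psi(Tc)$.

Call a configuration *complete* if it is a path from $\vdash$ to $\dashv$. Define complete transitions in the same way, regarding $h=(\alpha,\gamma)$ as an arrow from $\alpha$ to $\gamma$. A nonzero $c^\pm$ is complete if and only if $c$ is complete. Moreover, $c^-\neq0$ for every complete $c$, because the two letters contracted in $c^-$ form an outgoing path. So $c\mapsto c^-$ is a bijection from complete configurations of size $m+1$ to complete transitions of size $m$.

Extend $\psi$ by the rule $\psi(c)=\epsilon(c)\psi(Tc)$ to all complete configurations which some iterate of $T$ takes into $\mathcal O$. Put $\psi=0$ on the other complete configurations of size $m+1$. Define $\varphi(c^-)=\psi(c)$ for complete $c$, and let $\varphi$ vanish on transitions which are not complete.

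Then (3.3.4) holds by construction if $c$ is complete and reaches $\mathcal O$. For every other $c$ both sides are zero. Since $\varphi\neq0$, the lemma follows. ∎

The two lemmas show that the least $i$ satisfying $(*_i)$ is $m(F)$. In view of (3.3.2), this proves Theorem 3.3.1.

## 4. UNDECIDABILITY.

### 4.1. The automaton of a Turing machine.

**(4.1.1)** Let $\mathcal M$ be a deterministic Turing machine with tape cells $1,2,\dots$. It starts at cell 1 of a blank tape. We assume, as we may, that it never moves off the left end, and that its configuration stays fixed once it has halted. The halting problem for such machines is undecidable.

Let $\Delta$ be the set of possible contents of a cell: a tape symbol, or a tape symbol together with the head in some state. Let $\beta\in\Delta$ be the blank, and let $\iota\in\Delta$ be the initial content of cell 1. An element of $\Delta$ is *active* if it contains the head in a non-halting state.

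One step of $\mathcal M$ is given by a local rule
$$\delta:(\Delta\cup\{\#\})\times\Delta\times\Delta\to\Delta,$$
where $\#$ stands for the left end of the tape. On triples which do not arise from a legal step we define $\delta$ arbitrarily.

**(4.1.2) Proposition.** *From $\mathcal M$ one can effectively construct an automaton $F$ with $m(F)\ge2$, such that $m(F)<\infty$ if and only if $\mathcal M$ halts.*

The automaton will run $\mathcal M$ behind a marker which travels between the walls. The marker erases the computation on its way back, and then starts it again.

**(4.1.3) A local rule.** Put $\Theta=\Delta\sqcup\{\rhd,\lhd,\circ\}$, and call $\rhd,\lhd$ *markers*. A pair $(a,b)$ of elements of $\Theta\cup\{\#\}$ is *allowed* in two cases:

- $a\in\Delta\cup\{\#\}$, and $b$ is a marker or lies in $\Delta$;
- $a$ is a marker or $\circ$, and $b\in\{\circ,\#\}$.

We define a partial function $f(a,b,c)$ for $b\in\Theta$ and $a,c\in\Theta\cup\{\#\}$. It is undefined in the following three cases:

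(1) $(a,b)$ or $(b,c)$ is not allowed;

(2) $a=c=\#$;

(3) $a$ or $b$ is active, and $c\in\{\lhd,\#\}$.

In all other cases it is given by the table.

| $b$ | $f(a,b,c)$ |
|---|---|
| $b\in\Delta$ | $\delta(a,b,c)$ if $c\in\Delta$; $\ \delta(a,b,\beta)$ if $c=\rhd$; $\ \lhd$ if $c=\lhd$ |
| $\rhd$ | $\lhd$ if $c=\#$; $\ \iota$ if $a=\#$; $\ \delta(a,\beta,\beta)$ otherwise |
| $\lhd$ | $\rhd$ if $a=\#$; $\ \circ$ otherwise |
| $\circ$ | $\rhd$ if $a=\rhd$; $\ \circ$ otherwise |

The function $f$ acts on a word $\theta_1\dots\theta_m$ by replacing every $\theta_j$ with $f(\theta_{j-1},\theta_j,\theta_{j+1})$, where $\theta_0=\theta_{m+1}=\#$. The result is undefined if any of these values is undefined.

**(4.1.4) Lemma.** *Some nonempty word admits infinitely many iterations of $f$ if and only if $\mathcal M$ halts. Such a word has length at least $2$.*

*Proof:* By (1) and (2), a word on which $f$ is defined has length $m\ge2$. It consists of a word in $\Delta$, one marker, and a string of symbols $\circ$. Under iteration the marker $\rhd$ moves right until it reaches place $m$, where it becomes $\lhd$. Then it moves left until it reaches place 1, where it becomes $\rhd$. So every infinite orbit contains the word
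$$w_m=\rhd\circ\dots\circ .$$

Let us follow $w_m$. After $j$ steps, $1\le j\le m-1$, the letters before the marker are the first $j$ cells of $\mathcal M$ at time $j-1$. They include the head, and all later cells of $\mathcal M$ are blank. Condition (3) does not obstruct any of these $m-1$ steps.

Suppose that $\mathcal M$ has halted by time $m-2$. Then no active letter is present when the marker reaches place $m$, or while it returns. So the orbit comes back to $w_m$ and is infinite.

Suppose that $\mathcal M$ never halts. By (3), a step is undefined if the head is adjacent to the marker at place $m$, or is within two places of $\lhd$. So, as long as the orbit is defined, the letters before the marker form an initial segment of the true configuration of $\mathcal M$, and this segment contains the head. But the return of the marker would make the segment empty. Hence the orbit of $w_m$ is finite for every $m$. ∎

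**(4.1.5) Proof of Proposition 4.1.2.** Put $\Theta'=\Theta\times\{0,1\}$. Extend $f$ to $\Theta'$ by letting each letter keep its second coordinate. Lemma 4.1.4 remains true. If an infinite orbit exists, then by alternating the second coordinates we get one in which neighbouring letters are always distinct.

Let $\Sigma_1$ and $\Sigma_3$ be copies of $\Theta'\cup\{\#\}$. Let $\Sigma_0$ and $\Sigma_2$ be copies of the set consisting of $\#$ and the symbols $\langle a,b\rangle$, where $a\in\Theta'$, $b\in\Theta'\cup\{\#\}$ and $a\neq b$. In odd phases put
$$F(a,b)=\langle a,b\rangle$$
whenever this symbol exists. In even phases put
$$F(\langle a,b\rangle,\langle b,c\rangle)=f(a,b,c),\qquad F(\#,\langle b,c\rangle)=f(\#,b,c)$$
whenever the right side is defined. In all other cases $F$ is undefined.

Then $F$ is never defined on a pair of equal entries, so it is an automaton. Taking two successors of a row of odd phase amounts to checking that neighbouring letters are distinct and applying $f$ once. The proposition now follows from Lemma 4.1.4. ∎

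### 4.2. The main theorem and its consequences.

**(4.2.1) Theorem.** *There is an algorithm which assigns to a Turing machine $\mathcal M$ a finite set of integers $E_{\mathcal M}$ such that, for every field $k$:*

*(a) the toric ring $k[E_{\mathcal M}]$ and the Cohen–Macaulay tangent cone $G_k(E_{\mathcal M})$ are quadratic;*

*(b) if $\mathcal M$ does not halt, both rings are Koszul;*

*(c) if $\mathcal M$ halts, neither ring is Koszul.*

*Proof:* Take the automaton $F$ of Proposition 4.1.2 and its additive pair (3.2.4). Normalize the pair as in (1.2.3), and let $E_{\mathcal M}$ be the set defined in (2.1.1). These constructions are effective and do not involve $k$.

By Theorems 2.1.2, 2.2.2 and 3.3.1, each of the two rings is $n$-linear if and only if $n\le m(F)$. It remains to recall that $m(F)\ge2$, and that $m(F)$ is finite exactly when $\mathcal M$ halts. ∎

**(4.2.2) Corollary.** *Fix any field $k$. None of the following problems is algorithmically decidable.*

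*(a) Given a projective monomial curve defined by quadrics, decide whether its coordinate ring over $k$ is Koszul.*

*(b) Given a numerical semigroup whose tangent cone over $k$ is quadratic and Cohen–Macaulay, decide whether this tangent cone is Koszul.*

*(c) Given finitely many vectors in $\mathbf N^2$ with the same positive coordinate sum, decide whether all intervals of the semigroup they generate, ordered by divisibility, are Cohen–Macaulay over $k$.*

*Proof:* Parts (a) and (b) follow from the theorem. Part (c) follows from (a), since a standard graded affine semigroup ring is Koszul if and only if all these intervals are Cohen–Macaulay over the ground field [PRS]. ∎

**(4.2.3) Corollary.** *Fix any field $k$. There is no computable function $\nu$ such that every $\nu(\max E)$-linear ring $k[E]$ is Koszul.*

*Proof:* Whether $k[E]$ is $n$-linear depends only on the prime field of $k$. It can be decided by computing the first $n$ steps of a minimal resolution. So such a function would give an algorithm for (4.2.2)(a). ∎

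A function $\nu$ with this property does exist, since there are only finitely many sets $E$ with a given maximum. The corollary says that it has no computable upper bound.

**(4.2.4) Corollary.** *Fix a field $k$, and let $\mathcal C$ be a recursively enumerable family of sets $E$ such that $k[E]$ is Koszul for all $E\in\mathcal C$. Then there is a set $E\notin\mathcal C$ whose toric ring is Koszul over every field.*

*Proof:* Otherwise, by Theorem 4.2.1, $E_{\mathcal M}$ would belong to $\mathcal C$ exactly when $\mathcal M$ does not halt. The non-halting machines would then be recursively enumerable, which is false. ∎

Thus no system of finite, mechanically checkable certificates of Koszulness can account for all Koszul monomial curves.

## References.

[An] D. J. Anick, Diophantine equations, Hilbert series, and undecidable spaces, *Ann. of Math.* **122** (1985), 87–112.

[BF] J. Backelin, R. Fröberg, Koszul algebras, Veronese subrings and rings with linear resolutions, *Rev. Roumaine Math. Pures Appl.* **30** (1985), 85–97.

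[Car] A.-C. Caron, Linear bounded automata and rewrite systems: influence of initial configurations on decision properties, in: Lecture Notes in Comput. Sci. **493**, 74–89, Springer, 1991.

[Cav] G. Caviglia, The pinched Veronese is Koszul, *J. Algebraic Combin.* **30** (2009), 539–548.

[CDR] A. Conca, E. De Negri, M. E. Rossi, Koszul algebras and regularity, in: *Commutative Algebra* (I. Peeva, ed.), 285–315, Springer, 2013.

[DK] A. Dress, H. Krämer, Bettireihen von Faserprodukten lokaler Ringe, *Math. Ann.* **215** (1975), 79–82.

[Fr] R. Fröberg, Determination of a class of Poincaré series, *Math. Scand.* **37** (1975), 29–39.

[Gu] T. H. Gulliksen, Massey operations and the Poincaré series of certain local rings, *J. Algebra* **22** (1972), 223–232.

[HS] J. Herzog, D. I. Stamate, Quadratic numerical semigroups and the Koszul property, *Kyoto J. Math.* **57** (2017), 585–612.

[Ja] C. Jacobsson, Finitely presented graded Lie algebras and homomorphisms of local rings, *J. Pure Appl. Algebra* **38** (1985), 243–253.

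[LR] C. Löfwall, J.-E. Roos, Cohomologie des algèbres de Lie graduées et séries de Poincaré–Betti non rationnelles, *C. R. Acad. Sci. Paris* **290** (1980), A733–A736.

[OH] H. Ohsugi, T. Hibi, Toric ideals generated by quadratic binomials, *J. Algebra* **218** (1999), 509–527.

[PRS] I. Peeva, V. Reiner, B. Sturmfels, How to shell a monoid, *Math. Ann.* **310** (1998), 379–393.

[PP] A. Polishchuk, L. Positselski, *Quadratic Algebras*, University Lecture Series **37**, Amer. Math. Soc., 2005.

[Pr] S. Priddy, Koszul resolutions, *Trans. Amer. Math. Soc.* **152** (1970), 39–60.

[Ro] J.-E. Roos, Commutative non-Koszul algebras having a linear resolution of arbitrarily high order. Applications to torsion in loop space homology, *C. R. Acad. Sci. Paris* **316** (1993), 1123–1128.

[RS] J.-E. Roos, B. Sturmfels, A toric ring with irrational Poincaré–Betti series, *C. R. Acad. Sci. Paris* **326** (1998), 141–146.
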